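\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}[1]{\smallskip\noindent{\bf #1}\ }

\title{On the selection of a bound state in the 2D cubic Schr\"odinger equation with a generic potential}
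\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent This paper concerns the planar cubic Schr\"odinger equation with a decaying potential that may have any number of eigenvalues. We show that, for an open and dense set of potentials, every solution with small $L^2$ norm is asymptotic to a single nonlinear bound state plus a free wave. The nonlinear Fermi golden rule is not assumed: we prove that it holds generically, at every order, for the fixed cubic nonlinearity. The proof uses an analytic deformation of the potential which almost preserves the eigenvalues and concentrates the nonlinearity on a small circle. We also show that the conclusion is false for some radial potentials, so the restriction to generic potentials cannot simply be dropped.
\end{abstract}

\section{Introduction}

This paper describes the large time behavior of all small solutions of the cubic nonlinear Schr\"odinger equation (NLS)
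\begin{equation}\label{nls}
i\partial_t u=(-\Delta+V(x))u+\gamma|u|^2u,\qquad u(0)=u_0,\qquad x\in\R^2,
\end{equation}
where $\gamma\in\R\setminus\{0\}$ and the real potential $V$ decays faster than $|x|^{-3}$. This is a standard model for trapped condensates and for light in wave guides.

Each simple negative eigenvalue of $H=-\Delta+V$ gives rise to a branch of small bound states $e^{-iEt}\psi_E(x)$. In the linear equation all the eigenmodes persist forever. In the nonlinear equation one expects that at most one bound state survives.

We prove this for an open and dense set of potentials, with no limit on the number of eigenvalues. The only assumption on the data is that $\|u_0\|_{L^2}$ is small, and the conclusion is
$$u(t)=e^{-i\theta(t)}\psi_E+e^{it\Delta}v_++o(1)\qquad\text{in }L^2,\quad t\to+\infty,$$
see Theorem \ref{th:main}. We also prove that the same statement for all potentials is false, see Theorem \ref{th:ex}.

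The study of this problem began with Soffer and Weinstein \cite{sw1}, see also \cite{pw,gnt}. For \eqref{nls}, Kirr and Zarnescu \cite{kz1} assumed that $H$ has exactly one eigenvalue and that zero is a regular point of its spectrum. They showed that data which are small in $H^1$ and in a weighted $L^2$ space are attracted, at an algebraic rate, by the manifold of bound states. Convergence to one bound state was obtained by Mizumachi \cite{miz} for data small in $H^1$, and in \cite{kz2} for localized data and a wider class of nonlinearities. These papers all assume a single eigenvalue, and the case of two is posed as an open problem in \cite{kz1}. Our open set contains all the potentials admitted in \cite{kz1}.

When there are several eigenvalues, the modes lose energy through nonlinear resonances with the continuous spectrum, a mechanism identified by Sigal \cite{sig}. In three dimensions, two eigenvalues were treated by Tsai and Yau \cite{ty} and Soffer and Weinstein \cite{sw2}, and any number by Cuccagna and Maeda \cite{cm1,cm2,cm3}. See \cite{cm4} for dimension one, and \cite{ct} for planar ground states with an internal mode. All these results are conditional. They assume a \emph{nonlinear Fermi golden rule}, which says that certain coupling constants do not vanish. The order of these constants grows without bound as eigenvalues approach each other, and they become long sums of multiple integrals with no evident sign. The rule is expected to hold generically, see \cite{gs,gang}. In \cite{cm2} it is deduced for a generic \emph{nonlinearity} from a simpler nonvanishing hypothesis on the potential. That argument varies the Taylor coefficients of the nonlinearity and is not available for \eqref{nls}. We know of no earlier proof that the rule is generic, at arbitrary order, for a fixed nonlinearity.

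Such a proof is the main new ingredient here. We replace $V$ by $V+\Delta h/h$, where $h$ is large on a thin ring and equals one elsewhere. By the classical substitution $u=hv$, the linear part of the equation then carries the weight $h^2$ and the nonlinear part carries $h^4$. We choose $h$ so that $h^2-1$ is negligible while $h^4$ is dominant. In the limit, the linear operator is unchanged and the nonlinearity lives on a small circle. On that circle all the relevant Green functions are positive, so no cancellation can occur. Analytic continuation then carries the conclusion back to small perturbations of $V$.

The dynamical part of the proof adapts the refined profile method of Cuccagna and Maeda \cite{cm2,cm3,cm5}. As in \cite{miz}, local smoothing replaces the endpoint Strichartz estimate, which fails in the plane. The argument is arranged so that it needs neither finite energy nor any local decay beyond integrability in time.

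Section \ref{se:prelim} constructs a manifold of approximate solutions and coordinates near it. Section \ref{se:main} states the main theorem and proves its dynamical part. Genericity is proved in Section \ref{se:gen} and the counterexample is given in Section \ref{se:ex}. Section \ref{se:concl} lists what remains open.

\bigskip
\noindent{\bf Notations:} $\la x\ra=(1+|x|^2)^{1/2}$, and $\|\cdot\|_p$ is the norm of $L^p(\R^2)$.

$H^k_s=\{f:\la x\ra^sf\in H^k\}$ and $L^2_s=H^0_s$. We fix $\sigma=3/2$ and write $\|\cdot\|_\pm$ for the norm of $L^2_{\pm\sigma}$.

$\la f,g\ra=\int\bar fg\,dx$ and $(f,g)=\Re\la f,g\ra$.

$P_c$ is the continuous spectral projection of $H$, and $P_d=I-P_c$.

$R(\lambda)=(H-\lambda-i0)^{-1}$, and $R_0(\lambda)$ is the same operator for $V=0$.

$D$ is the real differential in $z\in\C^N$. For maps with values in a function space, $O(\cdot)$ refers to the norm of $L^2_\sigma$, and to that of $H^2_\sigma$ in the case of the profile $\Phi$.

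\section{Preliminaries. The manifold of approximate solutions.}\label{se:prelim}

Fix $\rho>3$, and let $\cV$ be the Banach space of real potentials with norm $\|\la x\ra^\rho V\|_\infty$. We use the following standard facts, valid for all $V\in\cV$, see \cite{ag,rs}.
\begin{itemize}
\item $H$ has finitely many negative eigenvalues $E_1\le\dots\le E_N$, with real orthonormal eigenfunctions $\psi_j\in C^1$, and $e^{\alpha|x|}\psi_j\in L^2$ for $\alpha<\sqrt{-E_j}$. There are no positive eigenvalues and no singular continuous spectrum. The wave operators exist and are complete.
\item A nonzero solution of $(H-\lambda)f=0$ does not vanish on any open set.
\item Let $-2\le k\le0$. If $\lambda<0$ is not an eigenvalue, $R(\lambda):H^k_s\to H^{k+2}_s$ is bounded for every $s$. If $\lambda>0$, then $I+R_0(\lambda)V$ is invertible on $L^2_{-\sigma}$, and $R(\lambda)=(I+R_0(\lambda)V)^{-1}R_0(\lambda)$ is bounded from $H^k_\sigma$ to $H^{k+2}_{-\sigma}$. In the latter case $R(\lambda):L^2_\sigma\to L^2_{-\sigma}$ is continuous in $(\lambda,V)$ and real analytic in $V$.
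\end{itemize}
For small $\|u_0\|_2$, equation \eqref{nls} has a unique global solution in $C(\R,L^2)\cap L^3_{loc}(\R,L^6)$, and its $L^2$ norm is conserved, see \cite[Chapter 4]{caz}.

We introduce three conditions on $V$. Section \ref{se:gen} shows that they are generic.

\medskip\noindent{\bf (H1)} $V\in\cV$, and zero is a regular point of the spectrum of $H$ in the sense of \cite{sch}. The definition is recalled in the proof of Lemma \ref{le:H1}.

\medskip Under (H1),
\begin{equation}\label{disp}
\|e^{-itH}P_c\|_{L^1\to L^\infty}\lesssim\frac1{|t|},\qquad
\|e^{-itH}P_c\|_{L^2_\sigma\to L^2_{-\sigma}}\lesssim\frac1{(1+|t|)\log^2(2+|t|)}.
\end{equation}
The first bound is due to Schlag \cite{sch}. The second goes back to Murata \cite{mur}. For our $\rho$ and $\sigma$ it follows from \cite[Theorem 1.1]{eg}, which gives this decay for $|t|>2$ between $L^1$ and $L^\infty$ with the weight $\log^2(2+|x|)$. For an interval $I$ put
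$$\|f\|_{Y(I)}=\|f\|_{L^\infty(I,L^2)}+\|f\|_{L^3(I,L^6)}+\|f\|_{L^2(I,L^2_{-\sigma})}.$$

\begin{lemma}\label{le:lin}
Assume (H1). If $f=P_cf$ solves $i\partial_tf=Hf+P_c(g_1+g_2)$ on $I\ni t_0$, then
$$\|f\|_{Y(I)}\lesssim\|f(t_0)\|_2+\|g_1\|_{L^2(I,L^2_\sigma)}+\|g_2\|_{L^1(I,L^2)}.$$
\end{lemma}

\pf{Proof.} The homogeneous estimates follow from \eqref{disp} by the $TT^*$ argument. Minkowski's inequality then handles $g_2$. The contribution of $g_1$ is bounded in $L^2L^2_{-\sigma}$ by Young's inequality, in $L^\infty L^2$ by duality, and in $L^3L^6$ by the Christ--Kiselev lemma \cite{ck}. $\Box$

\medskip
The following indices and couplings are those of \cite{cm2}. Suppose that the eigenvalues are simple. Let $\cM=\{m\in\mathbb Z^N:\sum_jm_j=1\}$, which contains the coordinate vectors $e_j$. For $m\in\cM$ and $z\in\C^N$ set
$$\|m\|=\sum_j|m_j|=2k_m+1,\qquad\lambda_m=\sum_jm_jE_j,\qquad z^m=\prod_{m_j>0}z_j^{m_j}\prod_{m_j<0}\bar z_j^{\,|m_j|}.$$
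Write $n\prec m$ if $|n_j|\le|m_j|$ for all $j$ and $\|n\|<\|m\|$. Define
$$\cS=\{m\in\cM:\ \lambda_n\le0\text{ for all }n\in\cM\text{ with }n\prec m\}.$$
If $j<l$ and $q$ is large, then $n=(q+1)e_l-qe_j$ has $\lambda_n>0$. An index $m$ with $\|m\|$ large has two large entries, so it lies above such an $n$. Hence $\cS$ is finite.

\medskip\noindent{\bf (H2)} The negative eigenvalues are simple, and the numbers $\lambda_m$, $m\in\cS$, are distinct and nonzero.

\medskip Split $\cS$ into $\cN=\{\lambda_m<0\}$ and $\cR=\{\lambda_m>0\}$, and put $Z(z)=(\sum_{m\in\cR}|z^m|^2)^{1/2}$. The definitions, together with the choice of a minimal index with $\lambda_n>0$, give:
\begin{itemize}
\item[(a)] If $n\prec m\in\cS$, then $n\in\cN$.
\item[(b)] If $m\in\cM\setminus\cS$, then $n\prec m$ for some $n\in\cR$. In particular $|z^m|\le|z|^2Z(z)$ for $|z|\le1$.
\item[(c)] Each pair $\{j,l\}$, $j\ne l$, is the support of an element of $\cR$. So $Z$ vanishes exactly on the coordinate axes.
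\end{itemize}
Put $\phi_{e_j}=\psi_j$. For $m\in\cS$ with $\|m\|\ge3$, define recursively the real functions
\begin{equation}\label{rec}
G_m=\sum\phi_n\phi_{n'}\phi_{n''},\qquad\text{and}\qquad\phi_m=R(\lambda_m)G_m\quad\text{if }m\in\cN.
\end{equation}
The sum runs over $n,n',n''\in\cM$ with $n-n'+n''=m$ and $\|n\|+\|n'\|+\|n''\|=\|m\|$. These indices are $\prec m$, so they lie in $\cN$. The sum is not empty: if $m_j<0<m_l$, take $n'=e_j$ and $n''=e_l$. The Fermi golden rule is

\medskip\noindent{\bf (H3)} $\Gamma_m=\Im\la G_m,R(\lambda_m)G_m\ra>0$ for every $m\in\cR$.

\medskip This condition does not depend on $\gamma$ or on the signs of the $\psi_j$. If $N\le1$, then (H2) and (H3) hold automatically.

Next we construct the refined profile of \cite{cm2}. We write $z\cdot\psi=\sum_jz_j\psi_j$ and $p=(|z_1|^2,\dots,|z_N|^2)$.

\begin{proposition}\label{pr:prof}
Assume (H1) and (H2). Near $z=0$ there are a real analytic map $\Phi(z)=z\cdot\psi+O(|z|^3)$ into $H^2_\sigma$ and real analytic functions $\varpi_j(p)$, with $\varpi_j(0)=E_j$, with the following property. If $X_0(z)=(-i\varpi_jz_j)_j$, the residual
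\begin{equation}\label{E0}
\cE_0=H\Phi+\gamma|\Phi|^2\Phi-iD\Phi X_0
\end{equation}
is a finite sum $\sum_{m\in\cM\setminus\cN}z^mF_m(p)$. The $F_m$ are real analytic with values in $H^2_\sigma$, and $F_m(0)=-(-\gamma)^{k_m}G_m$ for $m\in\cR$.
\end{proposition}

\pf{Proof.} We seek $\Phi=\sum_{m\in\cN}z^m\Phi_m(p)$ with real $\Phi_m\in H^2_\sigma$. Then $\gamma|\Phi|^2\Phi=\sum_{m\in\cM}z^mF_m$, where
$$F_m=\gamma\sum_{\substack{n,n',n''\in\cN\\ n-n'+n''=m}}\ \prod_jp_j^{(|n_j|+|n'_j|+|n''_j|-|m_j|)/2}\ \Phi_n\Phi_{n'}\Phi_{n''}.$$
The exponents are nonnegative integers. Also $iD\Phi X_0=\sum_{m\in\cN}(m\cdot\varpi)z^m\Phi_m$. So it suffices to solve
$$(H-m\cdot\varpi)\Phi_m+F_m=0\quad(m\in\cN),\qquad\la\psi_j,\Phi_{e_j}\ra=1\quad(1\le j\le N).$$
At $p=0$ we have $F_{e_j}=0$, and $F_m$ involves only the $\Phi_n$ with $n\prec m$. By \eqref{rec}, $\varpi_j=E_j$ and $\Phi_m=(-\gamma)^{k_m}\phi_m$ is a solution. The linearization there is block triangular. Its diagonal blocks are
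$$(f,\omega)\mapsto\big((H-E_j)f-\omega\psi_j,\ \la\psi_j,f\ra\big)\qquad\text{and}\qquad H-\lambda_m\quad(\|m\|\ge3).$$
They are isomorphisms by (H2), so the analytic implicit function theorem applies. $\Box$

\medskip
On the coordinate axes $\cE_0=0$. Hence the functions $Q_j(a)=\Phi(ae_j)$, $a\in\C$, are bound states. They satisfy $Q_j(e^{i\alpha}a)=e^{i\alpha}Q_j(a)$, and $\|Q_j(a)\|_2$ is strictly increasing in $|a|$.

The rest of this section uses only (H1). It applies to any real analytic $\Phi=z\cdot\psi+O(|z|^3)$ and any real analytic vector field $X_0$, with $\cE_0$ defined by \eqref{E0}. The eigenfunctions $\psi_j$ may be complex. If $V$ is even, it also applies on the subspace of odd functions, keeping only the odd $\psi_j$.

For small $z$ the form $(iD\Phi\zeta',D\Phi\zeta)$ is nondegenerate on $\C^N$. So there is a unique vector field $X=X_0+X_1$ such that
\begin{equation}\label{E}
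H\Phi+\gamma|\Phi|^2\Phi=iD\Phi X+\cE,\qquad(\cE,D\Phi\zeta)=0\quad\text{for all }\zeta\in\C^N.
\end{equation}
Since $D\Phi\zeta=\zeta\cdot\psi+O(|z|^2|\zeta|)$, we have
\begin{equation}\label{X1}
X_{1,j}=-i\la\psi_j,\cE_0\ra+O(|z|^2\|\cE_0\|_+),\qquad\cE=(P_c+B(z))\cE_0,
\end{equation}
where $B(z)=O(|z|^2)$ is a real analytic family of real linear operators on $L^2_\sigma$. The energy of the profile, $\cH(z)=\frac12(\Phi,H\Phi)+\frac\gamma4\|\Phi\|_4^4$, satisfies
\begin{equation}\label{DH}
D\cH\zeta=(iD\Phi X,D\Phi\zeta).
\end{equation}

\begin{lemma}\label{le:mod}
If $\eps=\|u_0\|_2$ is small, the solution of \eqref{nls} has a unique decomposition
$$u=\Phi(z)+\eta,\qquad(i\eta,D\Phi(z)\zeta)=0\quad\text{for all }\zeta\in\C^N,\qquad|z|+\|\eta\|_2\lesssim\eps,$$
and $z(t)$ is locally absolutely continuous. Put
$$w=\dot z-X(z),\qquad\cQ=\gamma(2\Phi|\eta|^2+\bar\Phi\eta^2),\qquad\cC=\gamma|\eta|^2\eta.$$
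Then, for all $\zeta\in\C^N$,
\begin{equation}\label{mod}
(iD\Phi w,D\Phi\zeta)=(\eta,D\cE\zeta)+(\cQ+\cC,D\Phi\zeta)+(i\eta,D^2\Phi(w,\zeta)).
\end{equation}
Moreover
\begin{equation}\label{eta}
i\partial_tP_c\eta=HP_c\eta+P_c(\cE+F+\cC),
\end{equation}
and
\begin{equation}\label{wF}
\begin{gathered}
|w|\lesssim\|D\cE\|_+\|\eta\|_-+\eps\|\eta\|_4^2,\qquad
\|F\|_+\lesssim\eps^2\|\eta\|_-+\eps\|\eta\|_4^2,\\
\|P_d\eta\|_{H^2_\sigma}\lesssim\eps^2\|\eta\|_-.
\end{gathered}
\end{equation}
\end{lemma}

\pf{Proof.} The implicit function theorem gives $z$ as a smooth function of $u$ in a small ball of $H^{-2}$, and $u\in W^{1,1}_{loc}(\R,H^{-2})$. The orthogonality conditions give the bound on $P_d\eta$.

The operator $L\eta=H\eta+\gamma(2|\Phi|^2\eta+\Phi^2\bar\eta)$ is symmetric for $(\cdot,\cdot)$, and by \eqref{E},
\begin{equation}\label{full}
i\partial_t\eta+iD\Phi w=L\eta+\cE+\cQ+\cC.
\end{equation}
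Differentiating the orthogonality conditions in $t$ gives
$$(i\partial_t\eta,D\Phi\zeta)=-(i\eta,D^2\Phi(X+w,\zeta)).$$
Differentiating \eqref{E} in $z$ gives $LD\Phi\zeta=iD^2\Phi(X,\zeta)+iD\Phi\,DX\zeta+D\cE\zeta$, so that
$$(L\eta,D\Phi\zeta)=-(i\eta,D^2\Phi(X,\zeta))+(\eta,D\cE\zeta).$$
Pairing \eqref{full} with $D\Phi\zeta$ now yields \eqref{mod}.

The bound on $w$ follows from \eqref{mod}, because $\|\cQ\|_+\lesssim\eps\|\eta\|_4^2$, $\|\cC\|_1\le|\gamma|\|\eta\|_2\|\eta\|_4^2$ and $D^2\Phi=O(|z|)$. Finally \eqref{eta} holds with $F=(L-H)\eta+\cQ-iP_cD\Phi w$, and $P_cD\Phi=O(|z|^2)$. $\Box$

\medskip
In particular $\eta$ and $P_c\eta$ have comparable norms in $L^2$, $L^6$ and $L^2_{-\sigma}$. We will also use the H\"older estimates
\begin{equation}\label{hold}
\|\eta\|_4^4\le\|\eta\|_2\|\eta\|_6^3,\qquad
|(\cQ,D\Phi\zeta)|\lesssim|z||\zeta|\|\eta\|_-^2,\qquad
|(\cC,D\Phi\zeta)|\lesssim|\zeta|\|\eta\|_6^3.
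\end{equation}

\section{Main Result. The selection of one bound state.}\label{se:main}

\begin{theorem}\label{th:main}
There is an open and dense set $\mathcal G\subset\cV$ with the following property. For $V\in\mathcal G$ and $\gamma\neq0$ there is $\eps_0>0$ such that, whenever $\|u_0\|_2\le\eps_0$, the solution of \eqref{nls} is global and
\begin{equation}\label{res}
\lim_{t\to+\infty}\big\|u(t)-e^{-i\theta(t)}\psi_E-e^{it\Delta}v_+\big\|_2=0.
\end{equation}
Here $\theta$ is a real function, $v_+\in L^2$, and $\psi_E$ is either zero or one of the bound states $Q_j(a)$. Moreover $\|\psi_E\|_2^2+\|v_+\|_2^2=\|u_0\|_2^2$.

One can take for $\mathcal G$ the set of potentials satisfying (H1)--(H3). It contains every potential satisfying (H1) with at most one negative eigenvalue.
\end{theorem}

The same holds as $t\to-\infty$, by time reversal. Unlike \cite{kz1}, the theorem gives no rate of convergence. For data that are merely in $L^2$, even the linear flow has no uniform rate of local decay.

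\pf{Proof of Theorem \ref{th:main}.} Theorem \ref{th:gen} below shows that $\mathcal G$ is open and dense. Fix $V\in\mathcal G$, and apply Lemma \ref{le:mod} with the profile of Proposition \ref{pr:prof}. For $m\in\cR$ put $g_m=-(-\gamma)^{k_m}P_cG_m$. We claim that
\begin{equation}\label{Eexp}
\cE=\sum_{m\in\cR}z^mg_m+O(|z|^2Z),\qquad D\cE\,X=-i\sum_{m\in\cR}\lambda_mz^mg_m+O(|z|^2Z).
\end{equation}
The first formula follows from Proposition \ref{pr:prof}, property (b) and \eqref{X1}. For the second, note that $X_0$ preserves $p$, so $D\cE_0X_0=-i\sum(m\cdot\varpi)z^mF_m$. All the other terms are $O(|z|^2Z)$, because $X_1=O(Z)$, $D\cE_0=O(|z|^2)$ and $DB\,X=O(|z|^2)$.

In the same way, $D\cE=O(|z|^2)$, and for $m\in\cR$,
\begin{equation}\label{rm}
r_m:=\frac d{dt}z^m+i\lambda_mz^m=O\big(\eps^2(Z+|w|)\big).
\end{equation}
The main estimate is the following.

\begin{lemma}\label{le:apriori}
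If $\eps=\|u_0\|_2$ is small, then $\|\eta\|_{Y([0,\infty))}+\|Z\|_{L^2(0,\infty)}\lesssim\eps$.
\end{lemma}

We first finish the proof of the theorem. By the lemma, \eqref{wF} and \eqref{hold}, we have $w\in L^2$, $\cE+F\in L^2L^2_\sigma$ and $\cC\in L^1L^2$ on $[0,\infty)$. Apply Lemma \ref{le:lin} to $P_c\eta(t)-e^{-i(t-t_0)H}P_c\eta(t_0)$ on $[t_0,\infty)$ and let $t_0\to\infty$. This shows that $e^{itH}P_c\eta(t)$ converges in $L^2$ to some $f_+=P_cf_+$.

By \eqref{disp} and density, $\|e^{-itH}f_+\|_-\to0$. Hence $\|\eta(t)\|_-\to0$ and $P_d\eta(t)\to0$. By completeness of the wave operators, $\|\eta(t)-e^{it\Delta}v_+\|_2\to0$ for some $v_+\in L^2$. Conservation of mass then gives
$$\|\Phi(z(t))\|_2^2\to\|u_0\|_2^2-\|v_+\|_2^2.$$
By \eqref{rm}, $z^m\in H^1(0,\infty)$ for $m\in\cR$, so $Z(z(t))\to0$. By (c), the limit set of $z(t)$ lies on the coordinate axes. It also lies in one level set of $\|\Phi\|_2$. These two sets meet in $\{0\}$ or in finitely many disjoint circles. The limit set is connected, so it is $\{0\}$ or lies in a single circle. This proves \eqref{res}.

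\pf{Proof of Lemma \ref{le:apriori}.} Let $I=[0,T]$, and assume $\|\eta\|_{Y(I)}+\|Z\|_{L^2(I)}\le K\eps$, with $K\geq1$. By continuity in $T$, it suffices to replace $K$ by a constant independent of $K$ and $T$ when $\eps\le\eps_0(K)$. Below, time norms are taken on $I$ and implicit constants do not depend on $K$ or $T$.

{\it The radiation.} By \eqref{wF}, \eqref{hold} and \eqref{rm},
\begin{equation}\label{small}
\|w\|_{L^2}+\|r_m\|_{L^2}+\|F\|_{L^2L^2_\sigma}+\|\cC\|_{L^1L^2}\lesssim K^3\eps^3.
\end{equation}
We take $\eps$ so small that $K^3\eps\le1$. Lemma \ref{le:lin} and \eqref{Eexp} give
\begin{equation}\label{etabd}
\|\eta\|_{Y(I)}\lesssim\eps+\|Z\|_{L^2}
\end{equation}
and
\begin{equation}\label{duh}
P_c\eta(t)=-i\sum_{n\in\cR}\int_0^te^{-i\tau H}g_n\,z^n(t-\tau)\,d\tau+\eta_1(t),\qquad\|\eta_1\|_{Y(I)}\lesssim\eps.
\end{equation}

{\it The energy of the profile.} By \eqref{DH}, $\frac d{dt}\cH(z)=-(iD\Phi w,D\Phi X)$. Use \eqref{mod} with $\zeta=X$, together with \eqref{Eexp} and \eqref{hold}. We obtain
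$$\frac d{dt}\cH(z)=\sum_{m\in\cR}\lambda_m(\eta,iz^mg_m)+O\Big(\eps^2\|\eta\|_-\big(Z+\|\eta\|_-+|w|\big)+\eps\|\eta\|_6^3\Big).$$
The integral of the error over $I$ is $O(K^3\eps^4)$, and $|\cH|\lesssim\eps^2$. Put $\kappa_{mn}(\tau)=\la g_m,e^{-i\tau H}g_n\ra$, which is integrable by \eqref{disp}. Extend $z^n$ by zero to negative times. Inserting \eqref{duh}, we find
\begin{equation}\label{fgr}
\Re\sum_{m,n\in\cR}\lambda_m\int_I\overline{z^m(t)}\int_0^\infty\kappa_{mn}(\tau)z^n(t-\tau)\,d\tau\,dt=O\big(\eps^2+\eps\|Z\|_{L^2}\big).
\end{equation}

{\it The damping.} We use \eqref{rm} for $t\ge\tau$, and $|z^n|\lesssim\eps^3$ for $t<\tau$. This gives
\begin{align*}
\|z^n(\cdot-\tau)-e^{i\lambda_n\tau}z^n\|_{L^2}
&\lesssim\min\big\{K\eps,\ \tau\|r_n\|_{L^2}+\tau^{1/2}\eps^3\big\}\\
&\lesssim K^3\eps\min\{1,\eps^2(1+\tau)\}.
\end{align*}
By dominated convergence, $\int_0^\infty|\kappa_{mn}(\tau)|\min\{1,\eps^2(1+\tau)\}\,d\tau\to0$ as $\eps\to0$. So, for $\eps\le\eps_0(K)$, we may replace the inner integral in \eqref{fgr} by
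$$z^n(t)\int_0^\infty\kappa_{mn}(\tau)e^{i\lambda_n\tau}d\tau=-i\la g_m,R(\lambda_n)g_n\ra\,z^n(t).$$
If $m\ne n$, then $\lambda_m\ne\lambda_n$ by (H2), and
$$\frac d{dt}\big(\overline{z^m}z^n\big)=i(\lambda_m-\lambda_n)\overline{z^m}z^n+\bar r_mz^n+\overline{z^m}r_n.$$
Hence $\int_I\overline{z^m}z^n\,dt=O(K^4\eps^4)$. Since $\Im\la g_m,R(\lambda_m)g_m\ra=\gamma^{2k_m}\Gamma_m$, the diagonal terms give
$$\sum_{m\in\cR}\lambda_m\gamma^{2k_m}\Gamma_m\|z^m\|_{L^2}^2\lesssim\eps^2+\eps\|Z\|_{L^2}.$$
By (H3), $\|Z\|_{L^2}\lesssim\eps$. Together with \eqref{etabd}, this proves the lemma. $\Box$

\section{Generic Potentials}\label{se:gen}

\begin{theorem}\label{th:gen}
The set $\mathcal G$ of potentials satisfying (H1)--(H3) is open in $\cV$. For every $V\in\cV$ there are real $W\in C_0^\infty$, arbitrarily close to zero in the Schwartz topology, such that $V+W\in\mathcal G$.
\end{theorem}

In this section a \emph{small perturbation} means the addition of such a $W$. Conditions (H1) and (H2) are handled by familiar arguments, in the spirit of \cite{uh}.

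\begin{lemma}\label{le:H1}
Condition (H1) is open, and can be achieved by a small perturbation. The number $N$ is locally constant on the set where it holds.
\end{lemma}

\pf{Proof.} Let $\mathcal K$ be the Hilbert space with norm $(\|\nabla f\|_2^2+\|f\|_-^2)^{1/2}$. It contains the constants, and $C_0^\infty$ is dense in it. By the logarithmic Hardy inequality it embeds compactly in $L^2_{-s}$ for every $s>1$. Thus the form $q_V(f)=\int|\nabla f|^2+V|f|^2$ is represented on $\mathcal K$ by the identity plus a compact operator, which depends continuously on $V$. Its Morse index is $N$.

Let $v=|V|^{1/2}$, let $U=\pm1$ satisfy $V=Uv^2$, and let $G_0$ be convolution with $-\frac1{2\pi}\log|x|$. By definition \cite{sch,eg}, zero is regular if $V\not\equiv0$ and the compression of $U+vG_0v$ to $v^\perp\subset L^2$ is invertible. This compression is self-adjoint and Fredholm.

If $g\perp v$ and $(U+vG_0v)g=cv$, then $f=c-G_0(vg)$ belongs to $\mathcal K$, solves $Hf=0$, and satisfies $g=Uvf$. Conversely, let $f\in\ker q_V$. Testing with the constant $1$ gives $\int Vf=0$. So $f+G_0(Vf)$ is harmonic with gradient in $L^2$, hence constant, and $g=Uvf$ lies in the kernel of the compression. Therefore (H1) holds exactly when $q_V$ is nondegenerate.

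Nondegeneracy is open and makes the index locally constant. If $0\le W\in C_0^\infty$ is nonzero, the form $\int W|f|^2$ is positive definite on $\ker q_V$, by unique continuation. So $q_{V+sW}$ is nondegenerate for small $s\ne0$. $\Box$

\begin{lemma}\label{le:H2}
Among potentials satisfying (H1), condition (H2) is open, and can be achieved by a small perturbation. The sets $\cN$ and $\cR$ are locally constant where it holds. When the eigenvalues are simple, the functions $\psi_j^2$ are linearly independent.
\end{lemma}

\pf{Proof.} The signs of $\lambda_m$, $m\in\cS$, are stable under perturbation. By (a) and (b) they determine $\cS$. This gives openness and local constancy.

If $E_j=E_l$ with $j\neq l$, choose $W$ with $\int W\psi_j\psi_l\ne0$, which is possible by unique continuation. The first order perturbation matrix is then not scalar, so the eigenvalue splits. After finitely many such steps all the eigenvalues are simple.

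Suppose now that $\sum_{j\le J}c_j\psi_j^2=0$ with $c_J\ne0$. Then $\psi_J^2\lesssim\sum_{j<J}\psi_j^2$, so $e^{\alpha|x|}\psi_J\in L^2$ for some $\alpha>\sqrt{-E_J}$. This contradicts the lower bound of \cite{fhhh}: if $V=o(|x|^{-1/2})$, no eigenfunction with eigenvalue $E<0$ satisfies $e^{\alpha|x|}\psi\in L^2$ with $\alpha>\sqrt{-E}$.

The derivative of $E_j$ in the direction $W$ is $\int W\psi_j^2$. By the independence just proved, a small perturbation makes $E_1,\dots,E_N$ rationally independent. This implies (H2). $\Box$

\medskip
Up to sign, $G_m$ depends continuously on $V$ where (H1) and (H2) hold. So each condition $\Gamma_m>0$ is open there. Since $\cR$ is finite, Theorem \ref{th:gen} reduces to the following statement.

\begin{proposition}\label{pr:fgr}
Assume (H1) and (H2), and let $m\in\cR$. Then $\Gamma_m>0$ can be achieved by a small perturbation.
\end{proposition}

\pf{Proof.} {\it Step 1. A nonlinearity supported on a circle.} For real $f$ we write $\Im R(\lambda)f$ for the imaginary part of the function $R(\lambda)f$. For $\lambda>0$ this defines a nonnegative symmetric operator, and
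$$\Im R(\lambda)=(I+R_0(\lambda)V)^{-1}\,\Im R_0(\lambda)\,(I+VR_0(\lambda)^*)^{-1}\ne0.$$
Choose a real $f_0\in C_0^\infty$ such that $\chi=\Im R(\lambda_m)f_0$ is not zero. The function $\chi$ is continuous and solves $(H-\lambda_m)\chi=0$. By unique continuation there is a point $x_0$ at which none of $\chi,\psi_1,\dots,\psi_N$ vanishes. After changing signs, they are all positive at $x_0$.

For $\lambda<0$ not an eigenvalue, we have $R=R_0-R_0VR_0+R_0VRVR_0$. The kernel of $R_0(\lambda)$ is square integrable in each variable, so the last two terms have bounded continuous kernels. Therefore
$$R(\lambda)(x,y)=-\frac1{2\pi}\log|x-y|+O(1)\qquad\text{for }|x-y|\le1.$$
Fix a circle $\Sigma=\{|x-x_0|=r_0\}$ so small that $\chi$ and all the $\psi_j$ are positive on $\Sigma$, and the kernels of $R(\lambda_n)$, for $n\in\cN$ with $\|n\|\ge3$, are positive on $\Sigma\times\Sigma$.

Let $\nu$ be arc length on $\Sigma$. Repeat the recursion \eqref{rec} with every product multiplied by $\nu$:
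$$\phi^\Sigma_{e_j}=\psi_j,\qquad G^\Sigma_l=\sum\phi^\Sigma_n\phi^\Sigma_{n'}\phi^\Sigma_{n''}\,\nu,\qquad\phi^\Sigma_l=R(\lambda_l)G^\Sigma_l\quad(l\in\cN,\ \|l\|\geq3).$$
By induction, each $G_l^\Sigma$ has a positive continuous density on $\Sigma$, and each $\phi_l^\Sigma$ is positive on $\Sigma$. These measures belong to $H^{-1}_\sigma$ by the trace theorem. By symmetry of the resolvent,
\begin{equation}\label{pos}
\la f_0,\Im R(\lambda_m)G_m^\Sigma\ra=\int\chi\,dG_m^\Sigma>0.
\end{equation}

{\it Step 2. The deformation.} Take $0\le\beta\in C_0^\infty(-1,1)$ with $\int\beta^2=1$. For $0<\delta<r_0/2$ put
$$b(x)=\delta^{-2/3}\beta\Big(\frac{|x-x_0|-r_0}\delta\Big),\qquad\mu=\delta^{-1/3}.$$
As $\delta\to0$, we have $\|b\|_{4/3}=O(\delta^{1/12})$ and $\mu\to\infty$, while $\mu^{-1}b^2$ converges weakly to $\nu$. By Lemma \ref{le:H2} there is a real $W_0\in C_0^\infty$ with $\sum_jm_j\int W_0\psi_j^2=1$. For $s\in[0,1]$ and small $\tau$, define
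$$A=1+sb,\qquad h=A^{1/2},\qquad\tilde V=V+\frac{\Delta h}h+\tau W_0.$$
Then $\tilde V-V\in C_0^\infty$. A tilde marks objects associated with $\tilde H=-\Delta+\tilde V$. The basic identity is
\begin{equation}\label{doob}
h(\tilde H-\lambda)(hv)=-\nabla\cdot(A\nabla v)+A(V+\tau W_0-\lambda)v.
\end{equation}
Although $\tilde V-V$ is very large, the linear theory of $\tilde H$ is close to that of $H$, as the next lemma shows. We prove it at the end of the section.

\begin{lemma}\label{le:lim}
The following hold as $(\delta,\tau)\to0$, uniformly in $s\in[0,1]$.

(i) The lowest $N$ eigenvalues satisfy $\tilde E_j\to E_j$, and the rest of the spectrum of $\tilde H$ lies in $[-o(1),\infty)$. With suitable signs, $\tilde\psi_j/h$ is bounded in $H^1_\sigma$ and tends to $\psi_j$ in $L^2_\sigma$. Also $\int W_0\tilde\psi_j^2\to\int W_0\psi_j^2$.

(ii) Let $\lambda\to\lambda_*$, where $\lambda_*$ is either negative and not an eigenvalue of $H$ (upper sign), or positive (lower sign). Let $f\in L^2_\sigma$ converge to $f_*$ in $H^{-1}_\sigma$. Then $h^{-1}\tilde R(\lambda)(f/h)$ is bounded in $H^1_{\pm\sigma}$ and tends to $R(\lambda_*)f_*$ in $L^2_{\pm\sigma}$.
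\end{lemma}

{\it Step 3. Analyticity.} By (i), there is $\tau_0>0$ such that, for all small $\delta$, the eigenvalues $\tilde E_1,\dots,\tilde E_N$ are simple for $(s,\tau)\in[0,1]\times[-\tau_0,\tau_0]$. On this rectangle $\Lambda(s,\tau)=\sum_jm_j\tilde E_j$ is real analytic, and we may assume
$$\partial_\tau\Lambda=\sum_jm_j\int W_0\tilde\psi_j^2\ge\frac12.$$
Moreover $\sup_s|\Lambda(s,0)-\lambda_m|\to0$ as $\delta\to0$. So there is a unique real analytic function $\tau(s)$ on $[0,1]$ with $\Lambda(s,\tau(s))=\lambda_m$. It satisfies $\tau(0)=0$ and $\sup_s|\tau(s)|\to0$ as $\delta\to0$. From now on $\tau=\tau(s)$.

Run the recursion \eqref{rec} for $\tilde H$, using its lowest $N$ eigenvalues and the index sets of $V$. This is possible: by (i) and (H2), the numbers $\tilde\lambda_n$ with $n\in\cN$, $\|n\|\ge3$, stay away from the spectrum of $\tilde H$. For fixed small $\delta$, the eigenfunctions and the resulting $\tilde G_m\in L^2_\sigma$ are real analytic in $s$. The energy $\tilde\lambda_m=\lambda_m$ does not depend on $s$. Hence
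$$\Gamma(s)=\Im\la\tilde G_m,\tilde R(\lambda_m)\tilde G_m\ra$$
is real analytic on $[0,1]$.

{\it Step 4. $\Gamma(1)>0$ for small $\delta$.} Take $s=1$, and put $v_l=\mu^{-k_l}\tilde\phi_l/h$ for $l\in\cN$. In \eqref{rec} we have $k_n+k_{n'}+k_{n''}=k_l-1$. So, for $l\in\cS$ with $\|l\|\ge3$,
$$f_l:=\mu^{-k_l}h\tilde G_l=\mu^{-1}(1+b)^2\sum v_nv_{n'}v_{n''},$$
and $v_l=h^{-1}\tilde R(\tilde\lambda_l)(f_l/h)$ when $l\in\cN$. We claim that, as $\delta\to0$, $f_l\to G_l^\Sigma$ in $H^{-1}_\sigma$, and that $v_l$ is bounded in $H^1_\sigma$ and tends to $\phi^\Sigma_l$ in $L^2_\sigma$.

For $l=e_j$ the statement about $v_l$ is Lemma \ref{le:lim}(i). For other $l\in\cN$ it follows from the statement about $f_l$ by Lemma \ref{le:lim}(ii). So assume that it holds for all $n\prec l$, and consider $f_l$. The term $\mu^{-1}(1+2b)v_nv_{n'}v_{n''}$ tends to zero in $H^{-1}_\sigma$ by the H\"older and Sobolev inequalities.

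For the remaining term, use polar coordinates around $x_0$, with radii in $J=[r_0/2,2r_0]$. The space $H^1(J\times S^1)$ embeds in $C^{1/2}(J,L^2(S^1))\cap L^\infty(J,H^{1/2}(S^1))$. By interpolation and the Arzel\`a--Ascoli theorem, it embeds compactly in $C(J,L^4(S^1))$. Thus $v_n,v_{n'},v_{n''}$ converge in this last space, and the unit ball of $H^1$ is equicontinuous in it. Since $\mu^{-1}b^2=\delta^{-1}\beta^2((r-r_0)/\delta)$, it follows that
$$\int\mu^{-1}b^2v_nv_{n'}v_{n''}\,g\,dx\ \longrightarrow\ \int\phi^\Sigma_n\phi^\Sigma_{n'}\phi^\Sigma_{n''}\,g\,d\nu,$$
uniformly for $\|g\|_{H^1}\le1$. This proves the claim.

Now apply Lemma \ref{le:lim}(ii) to $f_m$ at the energy $\lambda_m$:
$$\mu^{-k_m}h^{-1}\tilde R(\lambda_m)\tilde G_m\to R(\lambda_m)G_m^\Sigma\qquad\text{in }L^2_{-\sigma}.$$
By \eqref{pos}, $\Im\tilde R(\lambda_m)\tilde G_m\ne0$ for small $\delta$. The operator $\Im\tilde R(\lambda_m)$ is nonnegative, so the Cauchy--Schwarz inequality gives $\Gamma(1)>0$.

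Fix such a $\delta$. By analyticity, $\Gamma(s)>0$ for all but finitely many $s\in[0,1]$. As $s\to0$, $\tilde V-V$ tends to zero in $C_0^\infty$. For small $s$, therefore, $\tilde V$ satisfies (H1) and (H2) with the same index sets as $V$, and $\Gamma(s)$ is its constant $\Gamma_m$. $\Box$

\pf{Proof of Lemma \ref{le:lim}.} All the perturbations are supported in a fixed ball $\Omega$, and
\begin{equation}\label{bsmall}
\int b|v|^2\le\|b\|_{4/3}\|v\|^2_{L^8(\Omega)}=o(1)\|v\|_{H^1(\Omega)}^2.
\end{equation}

{\it The eigenvalues.} By \eqref{doob}, the min-max values of $\tilde H$ are those of the quotient
$$\int A\big(|\nabla v|^2+(V+\tau W_0)|v|^2\big)\Big/\int A|v|^2.$$
On the span of $\psi_1,\dots,\psi_j$ it is at most $E_j+o(1)$, because these functions are $C^1$ and $\|b\|_1\to0$. Since $A\ge1$, estimate \eqref{bsmall} shows that the numerator is at least $(1-o(1))q_V(v)-o(1)\|v\|_2^2$, and the denominator is at least $\|v\|_2^2$. So the quotient is at least $E_j-o(1)$ when $v\perp\psi_1,\dots,\psi_{j-1}$. This holds for $j\le N+1$, with $E_{N+1}=0$. The statements about the spectrum follow.

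{\it Two estimates.} Suppose that $v\in H^2_{\pm\sigma}$ solves $h(\tilde H-\lambda)(hv)=f$, with $\lambda$ bounded. Put
$$\|v\|_A^2=\int\la x\ra^{\pm2\sigma}A\big(|\nabla v|^2+|v|^2\big).$$
Multiply \eqref{doob} by $\la x\ra^{\pm2\sigma}\bar v$ and integrate. The Cauchy--Schwarz inequality and \eqref{bsmall} give
\begin{equation}\label{cacc}
\|v\|_A\lesssim\|f\|_{H^{-1}_\sigma}+\|v\|_\pm.
\end{equation}
The equation can also be written as
$$(H-\lambda)v=f+\Theta v,\qquad\Theta v=\nabla\cdot(sb\nabla v)-sb(V-\lambda)v-\tau AW_0v.$$
We have $\|sb\nabla v\|_{8/7}\le\|b\|_{4/3}^{1/2}\|A^{1/2}\nabla v\|_{L^2(\Omega)}$. The other two terms of $\Theta v$ are $o(1)\|v\|_A$ in $L^1$. Since $H^2\subset W^{1,8}\cap L^\infty$ and $\Theta v$ is supported in $\Omega$,
\begin{equation}\label{theta}
\|\Theta v\|_{H^{-2}_\sigma}=o(1)\|v\|_A.
\end{equation}

{\it Part (ii).} Let $v=h^{-1}\tilde R(\lambda)(f/h)$. Then $v=R(\lambda)(f+\Theta v)$. For $\lambda>0$ this holds because $v$ differs from the outgoing function $hv$ by a compactly supported $H^2$ function. By \eqref{theta},
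$$\|v-R(\lambda)f\|_\pm=o(1)\|v\|_A.$$
Combined with \eqref{cacc}, this bounds $\|v\|_A$ and proves (ii).

{\it The eigenfunctions.} Let $v=\tilde\psi_j/h$, so that $f=0$ and $\lambda=\tilde E_j$. Put $c=\la\psi_j,v\ra$, so that $|c|\le1$. On the complement of $\psi_j$, the inverse of $H-\tilde E_j$ is uniformly bounded from $H^{-2}_\sigma$ to $L^2_\sigma$. So \eqref{theta} gives $\|v-c\psi_j\|_+=o(1)\|v\|_A$, and \eqref{cacc} bounds $\|v\|_A$. The normalization $\int Av^2=1$ and \eqref{bsmall} give $|c|\to1$. They also give $\int W_0Av^2\to\int W_0\psi_j^2$. $\Box$

\section{Exceptional Potentials}\label{se:ex}

We now show that (H1) alone does not imply the conclusion of Theorem \ref{th:main}. Let $(r,\varphi)$ be polar coordinates.

\begin{theorem}\label{th:ex}
Let $V$ be radial and satisfy (H1). Suppose that the odd eigenfunctions of $H$ are spanned by a pair $\psi_\pm=f(r)e^{\pm i\varphi}$, with $f$ real and $\|\psi_\pm\|_2=1$. Then for every $\gamma\ne0$ there are data $u_0$, arbitrarily small in $H^1$, such that
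$$\la\psi_+,u(t)\ra\,\overline{\la\psi_-,u(t)\ra}$$
has no limit as $t\to+\infty$. In particular \eqref{res} fails for every choice of $\theta$, $\psi_E$ and $v_+$.
\end{theorem}

Such potentials exist in $C_0^\infty$. Take $V=-cU$ with $0\le U\in C_0^\infty$ radial and nonzero. Let $c$ be slightly above the value at which the first eigenvalue with angular momentum $\pm1$ appears, and avoid the discrete set of $c$ for which $q_V$ is degenerate.

Bound states arising from a degenerate eigenvalue were studied in \cite{gp}. Here they include a circle of dipoles, and we keep a dipole turning forever by sending in a sparse train of wave packets. Incoming radiation is used in a related way in \cite{gnt} to produce slow decay.

\pf{Proof of Theorem \ref{th:ex}.} We work with odd functions. Let $E_*$ be the eigenvalue of $\psi_\pm$ and let $\kappa=\int f^4dx$. For $z=(z_+,z_-)\in\C^2$ put
$$\Psi=z_+\psi_++z_-\psi_-,\qquad\ell=|z_+|^2-|z_-|^2,\qquad\Xi=z_+\bar z_-.$$

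{\it Step 1. The profile.} Among functions odd in $x_1$ and even in $x_2$, the eigenvalue $E_*$ is simple. The proof of Proposition \ref{pr:prof}, with $N=1$, gives real bound states in this class. These are the dipoles. The one with $P_d$ component $a(\psi_++\psi_-)/\sqrt2$ has frequency $E(a^2)=E_*+\frac32\gamma\kappa a^2+O(a^4)$.

Use the implicit function theorem to define $\Phi(z)$ by
$$P_d\Phi=\Psi,\qquad P_c\big[(H-E(|z|^2))\Phi+\gamma|\Phi|^2\Phi\big]=0.$$
The map $\Phi$ is real analytic. By uniqueness it commutes with phase shifts and rotations, and for $\ell=0$ it is a dipole up to these symmetries.

Take $X_0=-iE(|z|^2)z$. Then $\cE_0=\xi_+\psi_++\xi_-\psi_-$. By symmetry, $\xi_\pm$ is $z_\pm$ times a power series in $|z_+|^2,|z_-|^2$, and this series vanishes when $\ell=0$. Since $\la\psi_\pm,|\Psi|^2\Psi\ra=\kappa(\frac32|z|^2\mp\frac12\ell)z_\pm$, we get
$$\xi_\pm=\ell z_\pm\big(\mp\tfrac12\gamma\kappa+O(|z|^2)\big).$$
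As $P_c\cE_0=0$, formula \eqref{X1} shows that $\cE=\ell\,\cE_1(z)$, where $\cE_1=O(|z|^3)$ is real analytic. In particular $D\cE=O(|z|^4)$.

Let $u$ be a solution with $\|u\|_2\lesssim a$, decomposed as in Lemma \ref{le:mod}. By \eqref{X1},
\begin{equation}\label{Xi}
|\dot z+iE_*z|\lesssim a^3+|w|,\qquad\dot\Xi=i\gamma\kappa\,\ell\,\Xi+O(a^4|\ell|+a|w|).
\end{equation}
The angular momentum $J(z)=(\Phi,-i\partial_\varphi\Phi)$ is also a power series in $|z_\pm|^2$ that vanishes when $\ell=0$. Hence $J=\ell(1+O(|z|^2))$.

With $\zeta_0=(iz_+,-iz_-)$ we have $D\Phi\zeta_0=\partial_\varphi\Phi$ and $DJ\zeta=2(iD\Phi\zeta,D\Phi\zeta_0)$. Rotation invariance and \eqref{DH} give $DJ\,X=2D\cH\zeta_0=0$. So $\dot J=2(iD\Phi w,D\Phi\zeta_0)$. Use \eqref{mod} with $\zeta=\zeta_0$, and note that $D\cE\zeta_0=O(a^3|\ell|)$. We obtain
\begin{equation}\label{J}
\dot J=\cT(z,\eta)+O\Big(\|\eta\|_-\big(a^4\|\eta\|_-+a^3|\ell|+a^2|w|\big)+a\|\eta\|_6^3\Big),
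\end{equation}
where the torque is
$$\cT(z,\eta)=\gamma\int2\,\partial_\varphi|\Psi|^2\,|\eta|^2+\Re\big(\partial_\varphi(\Psi^2)\,\bar\eta^2\big)\,dx.$$

{\it Step 2. The incoming wave.} Fix a nonzero $g\in P_cH^2_\sigma$ of the form $g(r)\cos\varphi$. Let $g_k=g(r)\cos(\varphi-\varphi_k)$, with $\varphi_k=0$ for even $k$ and $\varphi_k=\pi/4$ for odd $k$. Let $T_k=16^k$. Given a small $a>0$, choose $k_0$ with $T_{k_0}^{-1/2}\le a^4$, and put
$$y(t)=\sum_{k\ge k_0}T_k^{-1/2}e^{-i(t-T_k)H}g_k.$$
Then $\|y(t)\|_{H^1}\lesssim a^4$. For $t\ge1$ we claim
\begin{equation}\label{y}
\|y\|_{L^2((t,\infty),L^2_{-\sigma})}\lesssim t^{-1/2},\qquad\|y\|^3_{L^3((t,\infty),L^6)}\lesssim a^4t^{-1}.
\end{equation}
By Lemma \ref{le:lin}, the terms with $T_k\ge t/2$ contribute $O(\min\{a^4,t^{-1/2}\})$ to both norms. By \eqref{disp}, $\|e^{-isH}g\|_-\lesssim(1+|s|)^{-1}$ and $\|e^{-isH}g\|_6\lesssim|s|^{-2/3}$. So the other terms contribute $O(a^4t^{-1/2})$ and $O(a^4t^{-1/3})$ respectively. This proves \eqref{y}.

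{\it Step 3. Solving backward.} For large $T$, let $u^T$ be the solution with
$$z(T)=(a,a)/\sqrt2,\qquad P_c\eta(T)=y(T).$$
The orthogonality conditions determine $P_d\eta(T)$. We have $\|u^T\|_2\sim a$. By conservation of mass and energy and the Gagliardo--Nirenberg inequality, $\|u^T(t)\|_{H^1}\lesssim a$ for all $t$.

Put $q=P_c\eta-y$. We claim that, uniformly in $T$ and for $1\le t\le T$,
\begin{equation}\label{back}
\|q\|_{Y([t,T])}\lesssim a^2t^{-1/2},\qquad|\ell(t)|\lesssim a^2t^{-1}.
\end{equation}
Both quantities vanish at $t=T$. By continuity, we may assume these bounds on $[t,T]$ with $a^{3/2}$ in place of $a^2$ and with constant one. Then, on $[t,T]$, \eqref{y} gives
$$\|\eta\|_{L^\infty L^2}\lesssim a^{3/2},\qquad\|\eta\|_{L^2L^2_{-\sigma}}\lesssim t^{-1/2},\qquad\|\eta\|_{L^3L^6}^3\lesssim a^4t^{-1}.$$
By \eqref{wF}, \eqref{hold} and Step 1,
\begin{equation}\label{wb}
\|w\|_{L^2(t,T)}\lesssim a^{7/2}t^{-1/2},\qquad\|\cE+F\|_{L^2L^2_\sigma}+\|\cC\|_{L^1L^2}\lesssim a^2t^{-1/2}.
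\end{equation}
Lemma \ref{le:lin} now gives the first bound in \eqref{back}. Consequently $\|\eta-y\|_{L^2L^2_{-\sigma}}\lesssim a^2t^{-1/2}$, and \eqref{J} gives
\begin{equation}\label{Jy}
\int_t^T|\dot J-\cT(z,y)|\,ds\lesssim a^4t^{-1}.
\end{equation}
Since $J(T)=0$ and $|\cT(z,y)|\lesssim a^2\|y\|_-^2$, the second bound in \eqref{back} follows.

Conservation of mass gives $|z|\sim a$. So $|\Xi|=\frac12(|z|^4-\ell^2)^{1/2}\sim a^2$ for $T_{k_0}/4\le t\le T$.

{\it Step 4. The effect of one packet.} Let $k\ge k_0$ and $4T_k\le T$. Take
$$t_1\in I_k^-=[T_k/4,T_k/2],\qquad t_2\in I_k^+=[2T_k,4T_k].$$
On $[t_1,t_2]$, the packets other than the $k$th have total $L^2L^2_{-\sigma}$ norm $O(a^4T_k^{-1/2})$. By \eqref{Xi} and \eqref{wb}, for $T_k+s\in[t_1,t_2]$,
$$|z(T_k+s)-e^{-iE_*s}z(T_k)|\lesssim\min\{a,\ a^3(1+|s|)\}.$$
Combine these facts with \eqref{Jy} and $\|e^{-isH}g\|_-\lesssim(1+|s|)^{-1}$. We get
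$$T_k\big(J(t_2)-J(t_1)\big)=\int_\R\cT\big(e^{-iE_*s}z(T_k),\,e^{-isH}g_k\big)\,ds+O(a^3).$$
The function $s\mapsto e^{-isH}g_k$ belongs to $L^2(\R,L^2_{-\sigma})$ and contains only the frequencies $e^{-is\lambda}$ with $\lambda\ge0$. The same frequency restriction holds for its square. Since $2E_*<0$, the second term of $\cT$ integrates to zero.

For the first term, use $\partial_\varphi|\Psi|^2=-4f^2\Im(\Xi e^{2i\varphi})$ and $e^{-isH}g_k=g(s,r)\cos(\varphi-\varphi_k)$. The result is
\begin{equation}\label{kick}
T_k\big(J(t_2)-J(t_1)\big)=-c_0\gamma\,\Im\big(\Xi(T_k)e^{2i\varphi_k}\big)+O(a^3),
\end{equation}
where $c_0=4\pi\int_\R\int_0^\infty f(r)^2|g(s,r)|^2\,r\,dr\,ds>0$.

{\it Step 5. No limit.} Let $k\geq k_0$ and $4T_{k+1}\le T$. We claim that, for small $a$, the oscillation of $\Xi$ on $[T_k/4,4T_{k+1}]$ exceeds $a^{9/2}$.

Suppose not, and let $I$ be any of the four intervals $I_k^\pm$, $I_{k+1}^\pm$. Integrate the second formula in \eqref{Xi} over $I$, using \eqref{back} and \eqref{wb}. This gives $\Xi(T_k)\int_I\ell\,dt=O(a^{9/2})$. Hence $\int_I\ell\,dt$ and $\int_IJ\,dt$ are $O(a^{5/2})$. Now average \eqref{kick} over $t_1$ and $t_2$, for $k$ and for $k+1$. Both $\Im\Xi(T_k)$ and $\Re\Xi(T_k)$ must be $O(a^{5/2})$. This contradicts $|\Xi|\sim a^2$ and proves the claim.

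For $T_{k_0}/4\le t\le T$ we have $\|\eta\|_2\lesssim a^4$. So \eqref{wF} gives
$$\la\psi_+,u^T\ra\,\overline{\la\psi_-,u^T\ra}=\Xi+O(a^7).$$
The family $u^T$ is bounded in $L^\infty(\R,H^1)\cap W^{1,\infty}(\R,H^{-1})$. Along a sequence $T\to\infty$ it converges in $C_{loc}(\R,L^2_{loc})$ to a solution $u$ of \eqref{nls} with $\|u(0)\|_{H^1}\lesssim a$. The products above converge locally uniformly in $t$. So $\la\psi_+,u\ra\overline{\la\psi_-,u\ra}$ oscillates by at least $a^{9/2}/2$ on $[T_k/4,4T_{k+1}]$ for every $k\ge k_0$, and has no limit.

If \eqref{res} held, $e^{i\theta(t)}u(t)$ would converge weakly, and this phase invariant product would have a limit. $\Box$

\section{Conclusions.}\label{se:concl}

For an open and dense set of potentials, every solution of \eqref{nls} with small mass resolves into one bound state and a free wave. The set is given by the explicit conditions (H1)--(H3), and every potential can be moved into it by an arbitrarily small, smooth, compactly supported perturbation. By Theorem \ref{th:ex}, the same conclusion does not hold for all potentials, even when zero is a regular point.

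A weaker statement remains open for the exceptional potentials: is every small solution attracted by the \emph{set} of all bound states? Theorem \ref{th:ex} does not answer this, since it only makes the solution drift along a family of dipoles. A positive answer would have to exclude small localized quasi-periodic solutions for every $V$, and our deformation gives no information at one fixed exceptional potential.

We also do not determine which branch a given solution selects. In view of the three dimensional results \cite{ty,sw2}, we expect the ground state branch to be selected for generic data. Finally, for localized data and several eigenvalues, it would be of interest to find decay rates that complement those of \cite{kz1,kz2}.

\begin{thebibliography}{99}\small

\bibitem{ag} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory, Ann. Scuola Norm. Sup. Pisa (4) 2 (1975), 151--218.

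\bibitem{caz} T. Cazenave, Semilinear Schr\"odinger Equations, Courant Lecture Notes 10, AMS, 2003.

\bibitem{ck} M. Christ and A. Kiselev, Maximal functions associated to filtrations, J. Funct. Anal. 179 (2001), 409--425.

\bibitem{cm1} S. Cuccagna and M. Maeda, On small energy stabilization in the NLS with a trapping potential, Anal. PDE 8 (2015), 1289--1349.

\bibitem{cm2} S. Cuccagna and M. Maeda, Coordinates at small energy and refined profiles for the nonlinear Schr\"odinger equation, Ann. PDE 7 (2021); arXiv:2004.01366.

\bibitem{cm3} S. Cuccagna and M. Maeda, A note on small data soliton selection for nonlinear Schr\"odinger equations with potential, arXiv:2107.13878.

\bibitem{cm4} S. Cuccagna and M. Maeda, On selection of standing wave at small energy in the 1D cubic Schr\"odinger equation with a trapping potential, arXiv:2109.08108.

\bibitem{cm5} S. Cuccagna and M. Maeda, Revisiting asymptotic stability of solitons of nonlinear Schr\"odinger equations via refined profile method, J. Evol. Equ. 22 (2022).

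\bibitem{ct} S. Cuccagna and M. Tarulli, On asymptotic stability in energy space of ground states of NLS in 2D, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 1361--1386.

\bibitem{eg} M. B. Erdo\u gan and W. R. Green, A weighted dispersive estimate for Schr\"odinger operators in dimension two, Comm. Math. Phys. 319 (2013), 791--811.

\bibitem{fhhh} R. Froese, I. Herbst, M. Hoffmann-Ostenhof and T. Hoffmann-Ostenhof, $L^2$-exponential lower bounds to solutions of the Schr\"odinger equation, Comm. Math. Phys. 87 (1982), 265--286.

\bibitem{gang} Z. Gang, Perturbation expansion and $N$-th order Fermi golden rule of the nonlinear Schr\"odinger equations, J. Math. Phys. 48 (2007); arXiv:math/0610381.

\bibitem{gs} Z. Gang and I. M. Sigal, On soliton dynamics in nonlinear Schr\"odinger equations, Geom. Funct. Anal. 16 (2006), 1377--1390.

\bibitem{gnt} S. Gustafson, K. Nakanishi and T.-P. Tsai, Asymptotic stability and completeness in the energy space for nonlinear Schr\"odinger equations with small solitary waves, Int. Math. Res. Not. (2004), 3559--3584.

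\bibitem{gp} S. Gustafson and T. V. Phan, Stable directions for degenerate excited states of nonlinear Schr\"odinger equations, SIAM J. Math. Anal. 43 (2011), 1716--1758.

\bibitem{kz1} E. Kirr and A. Zarnescu, On the asymptotic stability of bound states in 2D cubic Schr\"odinger equation, Comm. Math. Phys. 272 (2007), 443--468.

\bibitem{kz2} E. Kirr and A. Zarnescu, Asymptotic stability of ground states in 2D nonlinear Schr\"odinger equation including subcritical cases, J. Differential Equations 247 (2009), 710--735.

\bibitem{miz} T. Mizumachi, Asymptotic stability of small solitons for 2D nonlinear Schr\"odinger equations with potential, J. Math. Kyoto Univ. 47 (2007), 599--620.

\bibitem{mur} M. Murata, Asymptotic expansions in time for solutions of Schr\"odinger-type equations, J. Funct. Anal. 49 (1982), 10--56.

\bibitem{pw} C.-A. Pillet and C. E. Wayne, Invariant manifolds for a class of dispersive, Hamiltonian, partial differential equations, J. Differential Equations 141 (1997), 310--326.

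\bibitem{rs} M. Reed and B. Simon, Methods of Modern Mathematical Physics IV: Analysis of Operators, Academic Press, 1978.

\bibitem{sch} W. Schlag, Dispersive estimates for Schr\"odinger operators in dimension two, Comm. Math. Phys. 257 (2005), 87--117.

\bibitem{sig} I. M. Sigal, Nonlinear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions, Comm. Math. Phys. 153 (1993), 297--320.

\bibitem{sw1} A. Soffer and M. I. Weinstein, Multichannel nonlinear scattering for nonintegrable equations, Comm. Math. Phys. 133 (1990), 119--146.

\bibitem{sw2} A. Soffer and M. I. Weinstein, Selection of the ground state for nonlinear Schr\"odinger equations, Rev. Math. Phys. 16 (2004), 977--1071.

\bibitem{ty} T.-P. Tsai and H.-T. Yau, Classification of asymptotic profiles for nonlinear Schr\"odinger equations with small initial data, Adv. Theor. Math. Phys. 6 (2002), 107--139.

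\bibitem{uh} K. Uhlenbeck, Generic properties of eigenfunctions, Amer. J. Math. 98 (1976), 1059--1078.

\end{thebibliography}

\end{document}
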